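\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\mn}[1]{\lVert #1\rVert_{*}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{prop}[lem]{Proposition}

\title{Limit Profile for the high-temperature Ising model\\ on bounded-degree graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Glauber dynamics for the ferromagnetic Ising model has a Gaussian limit profile on every sequence of bounded-degree graphs with bounded susceptibility: its distance from stationarity is asymptotically the distance between two Gaussians with the same relative entropy. On random regular graphs, and on locally convergent vertex-transitive graphs, the profile is $\lVert N(e^{-\lambda\theta},1)-N(0,1)\rVert_{\TV}$ at every temperature above the critical one. This is the curve that Karageorgiou and Prodromidis found for the Curie-Weiss model. We first prove that information percolation is subcritical whenever the susceptibility is bounded, however fast the graph grows. We then approximate the logarithm of the density of the chain by a sum of small local terms.
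\end{abstract}

\section{Introduction}

Many large Markov chains stay far from equilibrium for a long time and then mix abruptly. This is the \emph{cutoff phenomenon}, surveyed in \cite{Salez}. The curve that the distance from equilibrium traces during the transition is the \emph{limit profile}. It is known for the hypercube \cite{DGM}, random transpositions \cite{Tey}, the Bernoulli-Laplace urn \cite{OTS} and symmetric exclusion \cite{Lac,Chen}, among other chains. These results use a special feature of the model, such as a product structure, an explicit spectrum, duality or a low-dimensional projection.

For the Glauber dynamics of the high-temperature Ising model, cutoff was proved on the complete graph by Levin, Luczak and Peres \cite{LLP}. Lubetzky and Sly proved it on tori up to the critical temperature \cite{LS1,LS2}, and on all graphs of maximum degree $\Delta$ when $\beta\Delta$ is below a small absolute constant \cite{LS3}. More recently, Pedrotti and Salez \cite{PS} obtained bounded windows from positive curvature, and Sly and Yang \cite{SY} extended information percolation to the Potts model. None of these works gives a profile. Karageorgiou and Prodromidis \cite{KP} found the profile on the complete graph, where the dynamics projects onto two coordinates, and pointed out that the problem was open in every other geometry.

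In this paper we treat all bounded-degree geometries, assuming only that the susceptibility is bounded. The main case of interest is that of graphs of exponential growth, such as expanders, near their critical temperature. In such a graph a disagreement has exponentially many vertices to spread to, so its small chance of survival does not bound its expected size. Nor can the graph be cut into nearly independent pieces, as in the reduction to product chains of \cite{LS1,LS4}.

The proof has two steps. In Section \ref{s:support} we show that the expected number of initial spins on which a spin at time $t$ depends decays exponentially. This set of spins is the update support of \cite{LS1,LS2}. In Section \ref{s:local} we use this to show that, near the mixing time, the gradient of the log-density is close to a family of small local functions. Asymptotic normality and the dependence on time both follow. Comparing the law of a chain with a local perturbation of equilibrium is in the spirit of Yau's relative entropy method \cite{Yau}, and the fluctuations of the log-density are the central object of the varentropy approach to cutoff \cite{Salez}.

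\subsection{Definitions and main results}

\begin{defn}[Ising model and Glauber dynamics]
Let $G$ be a finite graph with vertex set $V$, and let $\beta>0$.
\begin{itemize}
\item The Ising model is the probability measure $\pi(x)\propto\exp(\beta\sum_{i\sim j}x_ix_j)$ on $\{-1,1\}^V$. Its susceptibility is $\chi(G)=\max_i\sum_j\pi(x_ix_j)$.
\item In the Glauber dynamics each vertex $k$ is updated at rate $1$, and receives a new spin with mean $b_k(x)=\tanh(\beta\sum_{l\sim k}x_l)$. We write $P_t$ for the semigroup.
\end{itemize}
\end{defn}

\begin{defn}[Distance and entropy]
For an initial configuration $x$, let $\mu_t=P_t(x,\cdot)$, $h_t=\mu_t/\pi$ and $u_t=\log h_t$. Set
\[
\dd_x(t)=\lVert\mu_t-\pi\rVert_{\TV},\qquad H_x(t)=\mu_t(u_t),\qquad \dd(t)=\max_x\dd_x(t),\qquad H(t)=\max_xH_x(t).
\]
\end{defn}

Fix $\Delta\ge2$, $\beta>0$ and $\chi<\infty$. Let $\cG$ be the class of finite graphs with degrees at most $\Delta$ and $\chi(G)\le\chi$. We consider graphs $G_n\in\cG$ with $n$ vertices, where $n\to\infty$ along any sequence. Let $t_n$ be the time at which $H(t_n)=1/2$, and write
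\[
\Psi(a)=\lVert N(a,1)-N(0,1)\rVert_{\TV}.
\]
Throughout, $c,C>0$ depend only on $\Delta,\beta,\chi$ and on their subscripts.

\begin{thm}\label{t:general}
Let $G_n\in\cG$.
\begin{enumerate}
\item We have $\sup_{t\ge0}\big|\dd(t)-\Psi\big(\sqrt{2H(t)}\big)\big|\to0$.
\item Let $x_n$ be any initial configurations. Every subsequence has a further subsequence along which, for some measure $\rho$ on $[c,1]$ of mass at most $1$ and all $\theta\in\R$,
\[
\dd_{x_n}(t_n+\theta)\longrightarrow\Psi\bigg(\Big(\int e^{-2z\theta}\rho(\dd z)\Big)^{1/2}\bigg).
\]
\end{enumerate}
\end{thm}

Several exponentials can occur, as one sees from a graph made of isolated vertices and isolated edges in suitable proportions. On homogeneous graphs only one remains.

\begin{defn}
The sequence $G_n$ is modeled on a connected vertex-transitive graph $G_\infty$ if, for every fixed $r$, all but $n^{o(1)}$ vertices of $G_n$ have a rooted $r$-ball isomorphic to that of $G_\infty$.
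\end{defn}

\begin{thm}\label{t:profile}
Suppose that $G_n\in\cG$ is modeled on $G_\infty$. Let $m_t^\infty$ be the mean of a spin at time $t$ for the dynamics on $G_\infty$ started from all plus. Then $\lambda=-\lim_{t\to\infty}t^{-1}\log m_t^\infty$ exists and lies in $(0,1]$. Moreover, $t_n=(1+o(1))(2\lambda)^{-1}\log n$, and for every $\theta\in\R$,
\[
\dd(t_n+\theta)\xrightarrow[n\to\infty]{}\big\lVert N(e^{-\lambda\theta},1)-N(0,1)\big\rVert_{\TV}.
\]
\end{thm}

\begin{cor}\label{c:examples}
The conclusion of Theorem \ref{t:profile} holds in the following cases.
\begin{enumerate}
\item $G_n$ is a uniformly random $\Delta$-regular graph, $\Delta\ge3$, and $(\Delta-1)\tanh\beta<1$. Here $G_\infty$ is the regular tree, and the limits hold in probability.
\item The graphs $G_n$ are vertex-transitive and converge locally to an infinite graph $G_\infty$ of finite degree, and $\beta<\beta_c(G_\infty)$.
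\end{enumerate}
\end{cor}

The range in the first case is optimal. The mixing time is at least of order $\sqrt n$ when $(\Delta-1)\tanh\beta=1$ \cite{PrS}, and is exponential at lower temperatures \cite{DM}. After a shift of time, the Curie-Weiss profile of \cite{KP} is the curve of Theorem \ref{t:profile}, with $\lambda=1-\beta$ in their normalization. Unlike \cite{KP}, we specify the center $t_n$ through the entropy, and evaluate it only to first order.

\subsection{Reduction to a concentration estimate}

Let $x^k$ be $x$ with the spin at $k$ flipped. Put $\partial_kf(x)=\frac12x_k(f(x)-f(x^k))$, which does not depend on $x_k$, and $\nabla f=(\partial_kf)_{k\in V}$. The flip rates $c_k=(1-x_kb_k)/2$ lie in $[q,1]$, where $q=(1-\tanh(\beta\Delta))/2$. With $\alpha_k=1-b_k^2$, the generator, the carr\'e du champ and the Dirichlet form are
\[
\cL f=\sum_k(b_k-x_k)\partial_kf,\qquad \Gamma(f)=2\sum_kc_k(\partial_kf)^2,\qquad \cE(f,g)=-\pi(f\cL g)=\sum_k\pi(\alpha_k\partial_kf\,\partial_kg).
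\]
Writing $\delta_k(y)=u_t(y^k)-u_t(y)$, the entropy production is
\[
I_x(t):=-H_x'(t)=-\mu_t(\cL u_t)=\frac12\sum_k\mu_t\big(c_k\delta_k(e^{\delta_k}-1)\big).
\]
Lemma \ref{l:flips} below gives $|\partial_ku_t|\le C$ for $t\ge1$. For such $t$, the quantity $I_x(t)$ is therefore comparable to $\mu_t(|\nabla u_t|^2)$. It equals $\mu_t(\Gamma(u_t))+O(\varepsilon_x(t))$, where
\[
\varepsilon_x(t):=\mu_t\big|\Gamma(u_t)-\mu_t(\Gamma(u_t))\big|+\sum_k\mu_t\big(|\partial_ku_t|^3\big)\le CI_x(t).
\]

\begin{lem}\label{l:reduction}
If $s_n\ge1$ and $\int_{s_n}^\infty\varepsilon_{x_n}(t)\,\dd t\to0$, then $\dd_{x_n}(s_n)-\Psi\big(\sqrt{2H_{x_n}(s_n)}\big)\to0$.
\end{lem}

\begin{proof}
Write $x=x_n$. Fix $\xi\in\R$ and put $\zeta=\mathrm i\xi-\xi^2$ and $\varphi(t)=\mu_t(e^{\mathrm i\xi u_t})=\pi(h_t^{1+\mathrm i\xi})$. Since $\partial_th_t=\cL h_t$, reversibility gives
\[
\varphi'(t)=-\frac{1+\mathrm i\xi}2\sum_k\mu_t\Big(c_ke^{\mathrm i\xi u_t}(e^{\mathrm i\xi\delta_k}-1)(e^{\delta_k}-1)\Big)=-\zeta I_x(t)\varphi(t)+O_\xi(\varepsilon_x(t)).
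\]
We have $\varphi(\infty)=1$ and $\operatorname{Re}\zeta\le0$. Integrating the derivative of $\varphi(t)e^{\zeta(H_x(s_n)-H_x(t))}$ over $[s_n,\infty)$ yields $\varphi(s_n)=e^{\zeta H_x(s_n)}+o(1)$.

Suppose that $H_x(s_n)\to a^2/2<\infty$ along a subsequence. Then the law of $u_{s_n}$ under $\mu_{s_n}$ tends to $N(a^2/2,a^2)$. This is the law, under $N(a,1)$, of the log-density of $N(a,1)$ with respect to $N(0,1)$. Hence $\dd_x(s_n)=\mu_{s_n}((1-e^{-u_{s_n}})_+)\to\Psi(a)$. If instead $H_x(s_n)\to\infty$, apply this at the later time when $H_x=a^2/2$. Since $\dd_x$ is decreasing and $a$ is arbitrary, $\dd_x(s_n)\to1$.
\end{proof}

\section{Analysis of the update support}\label{s:support}

All estimates in this section are uniform over $G\in\cG$. By Griffiths' inequality, $\cG$ is closed under taking induced subgraphs. We write $B(A,r)$ for the $r$-neighborhood of a vertex or set $A$. For a nonnegative matrix, $\mn{\cdot}$ is the largest of its row and column sums. It bounds the operator norm on every $\ell^p$.

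We run all copies of the dynamics with the same updates. An update at $k$ carries a uniform mark in $[0,1]$, and produces a plus if the mark is at most $(1+b_k)/2$. This coupling is monotone. Let $X^\pm$ be the copies started from all plus and all minus, and set
\[
D_t=\{i:X_t^+(i)\ne X_t^-(i)\},\qquad m_t(i)=\E X_t^+(i)=\PR(i\in D_t).
\]
Given the updates in $(s,t]$, the spin at $i$ at time $t$ is an increasing function of the configuration at time $s$. The \emph{support} $S_{s,t}(i)$ is the set of coordinates on which this function depends. In particular, $S_{0,t}(i)\ne\emptyset$ exactly when $i\in D_t$. Define the matrices
\[
\mathsf S_t(i,j)=\PR(j\in S_{0,t}(i)),\qquad \mathsf G_t(i,j)=\pi(x_jP_tx_i).
\]
The coupling gives
\begin{equation}\label{e:lip}
\lVert\partial_jP_tf\rVert_\infty\le\sum_i\mathsf S_t(i,j)\lVert\partial_if\rVert_\infty.
\end{equation}
The goal of this section is the following theorem.

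\begin{thm}\label{t:support}
For all $t\ge0$ we have $\mn{\mathsf S_t}\le Ce^{-ct}$. Moreover, uniformly in $G$ and $i$, as $t\to\infty$,
\[
\E|S_{0,t}(i)|=e^{o(t)}m_t(i)\qquad\text{and}\qquad\sum_j\mathsf G_t(i,j)=e^{o(t)}m_t(i).
\]
\end{thm}

\subsection{Basic estimates}

The \emph{cone} of $i$ over $(s,t]$ is obtained by starting from $\{i\}$ at time $t$, going back to time $s$, and adding the neighbors of every current member that is updated. It contains the support. A \emph{thread} is a sequence of updates at increasing times in which consecutive vertices are within distance $2$. In a time interval of length $r$, the expected number of threads of length $\ell$ that begin or end within distance $2$ of a given vertex is at most
\begin{equation}\label{e:speed}
(Cr/\ell)^\ell.
\end{equation}
This also bounds the probability that the cone of $i$ leaves $B(i,\ell)$, or that $i$ lies in the cone of a vertex outside $B(i,\ell)$. For fixed $r$, the total size of the cones containing a given vertex thus has bounded moments of all orders.

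Given a large parameter $N\ge|V|$, a quantity is \emph{negligible} if it is $N^{-\omega(1)}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. For every $r=o(\log N)$ there is an $R=o(\log N)$ for which $(Cr/R)^R$ is negligible. We call this fact \emph{finite speed}. Balls of radius $o(\log N)$ have $N^{o(1)}$ vertices.

\begin{lem}\label{l:flips}
Let $t\ge1$. Let $\tilde P$ be the transition kernel over $[0,t]$ of the dynamics with $\ell$ additional flips, forced at prescribed vertices and at prescribed times in $[0,t]$. Then $\tilde P(x,y)\le C^\ell P_t(x,y)$ for all $x,y$.
\end{lem}

\begin{proof}
By splitting the interval, we may assume $t\le2$. The unforced jump times have a density, namely the product of the rates at those jumps and of $\exp(-\int\sum_lc_l)$. Ending at $y$ prescribes the parity of the number $N_l$ of unforced jumps at each vertex $l$. Let $\tilde\E$ denote expectation for the forced dynamics from $x$, conditioned to end at $y$.

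Fix a set $\Lambda$ with outer boundary $\partial\Lambda$, and fix the jump times outside $\Lambda$. Write $N_A=\sum_{l\in A}N_l$. Only the factors indexed by $\Lambda\cup\partial\Lambda$ depend on the trajectory in $\Lambda$. Their product lies between $C^{-|\Lambda|}q^{N_\Lambda+N_{\partial\Lambda}}$ and $1$. Its integral $\mathcal Z$ over the jump times in $\Lambda$, with any prescribed parities, therefore satisfies
\[
C^{-|\Lambda|}q^{N_{\partial\Lambda}}\le\mathcal Z\le e^{2|\Lambda|}.
\]
For $\Lambda=\{l\}$, the conditional mean of $e^{\xi N_l}$ is likewise at most $Cq^{-N_{\partial\Lambda}}\exp(2e^\xi)$. Take $\xi=2\Delta\log(1/q)$. Jensen's inequality gives $\tilde\E N_l\le C+\frac12\max_k\tilde\E N_k$, so $\tilde\E N_l\le C$ for every $l$.

Now let $\Lambda$ be the set of vertices with a forced flip. Comparing the values of $\mathcal Z$ with and without forcing, and using Jensen's inequality again, we get
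\[
P_t(x,y)/\tilde P(x,y)\ge C^{-\ell}\,\tilde\E\big(q^{N_{\partial\Lambda}}\big)\ge C^{-\ell}q^{C\ell}.\qedhere
\]
\end{proof}

We use the following theorem of Bauerschmidt and Dagallier \cite[Theorem 1.1]{BD}. A ferromagnetic Ising model with an arbitrary external field satisfies a log-Sobolev inequality, with a constant that depends only on the norm of the coupling matrix and on the zero-field susceptibility. So if $\pi'$ is $\pi$ conditioned on any spins outside any set $\Lambda$, then
\begin{equation}\label{e:lsi}
\operatorname{Ent}_{\pi'}(f^2)\le C\sum_{k\in\Lambda}\pi'\big((\partial_kf)^2\big).
\end{equation}
The standard consequences are a spectral gap of at least $c$, the bound $H_x\le CI_x$, and hypercontractivity: $P_s$ is a contraction from $L^p$ to $L^{p'}$ when $p'-1=(p-1)e^{cs}$. For a family $v=(v_k)$ of functions, let $\lVert v\rVert_{[p]}$ be the $\ell^p$ norm of $(\lVert v_k\rVert_\infty)_k$. Herbst's argument and the entropy inequality give
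\begin{equation}\label{e:herbst}
\mu_t|f-\pi(f)|\le C\lVert\nabla f\rVert_{[2]}\sqrt{1+H_x(t)}.
\end{equation}

The next lemma uses two familiar devices: comparison with a plus boundary condition \cite{MO,MS}, and the monotonicity of the density of $X^+$ \cite{PW}.

\begin{lem}\label{l:basic}
\begin{enumerate}
\item If $R\ge1$ and $t\ge CR$, then on any ball of radius $R$ the law of $X_t^+$ is at most $C$ times the marginal of $\pi$.
\item We have $m_t(i)\le Ce^{-ct}$ and $\mn{\mathsf G_t}\le Ce^{-ct}$.
\item Entrywise, $e^{-s}m_t\le m_{t+s}\le m_t$ and $e^{-s}\mathsf G_t\le\mathsf G_{t+s}\le\mathsf G_t$. Also, $\pi(\partial_jP_tx_i)\le C\mathsf G_t(i,j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Around every vertex $i$ there is a sphere of radius at most $\lceil2\chi\rceil$ on which the sum of $\pi(x_ix_k)$ is at most $1/2$. Simon's inequality \cite{Simon} states that $\pi(x_ix_j)\le\sum_k\pi(x_ix_k)\pi(x_kx_j)$, where $k$ runs over a set separating $i$ from $j$. Iterating it gives
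\begin{equation}\label{e:tail}
\sum_{j\notin B(i,r)}\pi(x_ix_j)\le Ce^{-cr}.
\end{equation}
By the GHS inequality \cite{GHS}, nonnegative fields can only decrease covariances. View a plus boundary condition outside a set $B$ as a bounded field on the inner boundary of $B$. Together with Griffiths' inequality and \eqref{e:tail}, this shows that for $A\subseteq B$,
\begin{equation}\label{e:boundary}
\pi(x_v\mid x_{A\cup B^c}\equiv1)-\pi(x_v\mid x_A\equiv1)\le Ce^{-c\operatorname{dist}(v,B^c)}.
\end{equation}
The chain $X^+$ is dominated by the chain in which $B^c$ is frozen at plus. Let $P^B$ be its semigroup and $\pi^B$ its stationary law. Since $\min\pi^B\ge q^{|B|}$, hypercontractivity gives $\lVert P^B_s\rVert_{2\to\infty}\le e$ for $s\ge C\log(1+|B|)$. By duality, $\lVert P^B_{2s}\rVert_{1\to\infty}\le e^2$.

For the first claim, let $\Lambda$ be the ball and $B=B(\Lambda,C'R)$. The density $P_t(y,+)/\pi(+)$ of $X_t^+$ is increasing in $y$, and so is its conditional expectation given $y_\Lambda$. The density on $\Lambda$ is thus largest at all plus. For $t\ge CR$ its value there is at most
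\[
e^2\,\frac{\pi^B(x_\Lambda\equiv1)}{\pi(x_\Lambda\equiv1)}\le e^2\big(1+Ce^{-cC'R}\big)^{|\Lambda|},
\]
where we revealed the spins of $\Lambda$ one at a time and used \eqref{e:boundary}. This is bounded if $C'$ is large. Next take $B=B(i,\delta t)$ with $\delta$ small. The $2\to\infty$ bound and the spectral gap give $m_t(i)\le\pi^B(x_i)+Ce^{-ct}\le Ce^{-ct}$.

The function $m_t(i)$ decreases by monotonicity, and $m_t'(i)=\E b_i(X_t^+)-m_t(i)\ge-m_t(i)$. Since $P_tx_i$ and $b_j$ are increasing, the FKG inequality gives
\[
0\le-\frac{\dd}{\dd t}\mathsf G_t(i,j)=\pi(\alpha_j\partial_jP_tx_i)=\pi\big((x_j-b_j)P_tx_i\big)\le\mathsf G_t(i,j).
\]
This proves the third claim. Finally, $\mathsf G_t$ is symmetric and $\mathsf G_t(i,j)\le\min(e^{-ct},\pi(x_ix_j))$. Use the first bound inside $B(i,\delta t)$ and \eqref{e:tail} outside it to bound $\mn{\mathsf G_t}$.
\end{proof}

\subsection{Gradients near equilibrium}

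The product rule gives the commutation relation behind the classical high-temperature estimates \cite[Chapter I]{Lig}:
\[
\partial_j\cL f=(\cL-1)\partial_jf+\sum_{k\sim j}A_{jk}\partial_kf,\qquad A_{jk}g(x):=\partial_jb_k(x)\,g(x^j).
\]
Note that $c\le\partial_jb_k\le1$ for $j\sim k$. A \emph{path} $\gamma:j\to k$ consists of vertices $j=j_0\sim\dots\sim j_\ell=k$ and jump times $0<s_1<\dots<s_\ell<t$, with $\ell\ge0$. Let $\dd\gamma$ be $e^{-t}$ times the product of counting measure on the vertices and Lebesgue measure on the times. Iterating Duhamel's formula, we obtain
\begin{equation}\label{e:paths}
\partial_jP_tf=\sum_k\int_{\gamma:j\to k}P_{s_1}A_{j_0j_1}P_{s_2-s_1}\cdots A_{j_{\ell-1}j_\ell}P_{t-s_\ell}\,\partial_kf\ \dd\gamma.
\end{equation}

\begin{lem}\label{l:Lp}
Let $\mathsf K_{p,t}(j,i)=\lVert\partial_jP_tx_i\rVert_{L^p(\pi)}$. For $p\ge2$ and $t\ge C\log p$, we have $\mn{\mathsf K_{p,t}}\le Cp^Ce^{-ct}$.
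\end{lem}

\begin{proof}
Each $A_{jk}$ has norm at most $C$ on every $L^p(\pi)$. Apply \eqref{e:paths} over a time $r=C\log p$ to $f=P_{t-r}x_i$, and use hypercontractivity on each factor $P_s$. With $\mathsf A$ the adjacency matrix, this gives $\mathsf K_{p,t}\le e^{Cr\mathsf A}\mathsf K_{2,t-r}$ entrywise. So it suffices to treat $p=2$.

By H\"older's inequality, $\mathsf K_{2,t}\le\delta^{-2}\mathsf K_{1,t}+\delta\mathsf K_{4,t}$ for every $\delta>0$. Lemma \ref{l:basic} bounds $\mathsf K_{1,t}$, and the previous paragraph bounds $\mathsf K_{4,t}$, with a constant $r$. For small $\delta$ we get
\[
\mn{\mathsf K_{2,t}}\le Ce^{-ct}+\tfrac12\mn{\mathsf K_{2,t-r}}.
\]
Since $\mn{\mathsf K_{2,t}}$ is bounded for $t\le r$, the claim follows.
\end{proof}

\subsection{Sparsity of the disagreements}

The bound on $m_t$ says that $D_t$ has low density. We need the stronger statement that, w.o.p., it has no dense spots.

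\begin{prop}\label{p:sparse}
Uniformly over $|V|\le N$, $s\le\log^2N$ and $\Lambda\subseteq V$, w.o.p.
\[
|D_s\cap\Lambda|\le N^{o(1)}\big(1+e^{-cs}|\Lambda|\big).
\]
\end{prop}

\begin{proof}
Let $Y$ be the chain started from all plus at time $-\log^2N$. By Lemma \ref{l:basic}, w.o.p.\ it agrees from time $0$ on with the chain started from all minus at time $-\log^2N$. By spin-flip symmetry, it suffices to prove the bound for the set $D'_s$ where $Y_s$ and $X_s^+$ differ. We will join these two configurations through configurations at which the gradient contracts.

\medskip\noindent\textbf{Step 1: Good configurations.}
Put $T=\sqrt{\log N}$ and $p=\log^{10}N$. By finite speed, there are $R=o(\log N)$ and a negligible $\delta$ such that $\partial_jP_Tx_i$ is uniformly within $\delta$ of a function of the spins in $B(i,R)$. Set $\mathsf K(j,i)=e\,\mathsf K_{p,T}(j,i)+4\delta$. Lemma \ref{l:Lp} gives $\mn{2\mathsf K}\le e^{-cT}$. Call $y$ \emph{good} if
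\[
\partial_jP_Tx_i(y)\le\mathsf K(j,i)\qquad\text{for all }i,j.
\]
Apply Markov's inequality in $L^p(\pi)$ to the local approximations, and then the first part of Lemma \ref{l:basic}. We find that a chain which has run from all plus for time at least $s_0:=CR$ is good with probability at least $1-CN^2e^{-p}$.

Fix $\tau\in[s_0,\log^2N]$. Let $\mathcal B$ be the event that, for some update in $[-\log^2N,0]$, the chain started from all plus just before that update is not good at time $\tau$. Just after that update the chain has at most one minus. By the Mecke formula and Lemma \ref{l:flips}, $\PR(\mathcal B)\le N^4e^{-p}$.

To \emph{override} an update means to force its outcome to be plus. Let $\ell=\lceil\log^3N\rceil$, and condition on the vertices and times of all updates up to time $\tau$. W.o.p.\ there are fewer than $N^2$ of them. For a given set of at most $\ell$ updates, the conditional probability that $\mathcal B$ occurs after overriding them is at most $q^{-\ell}$ times that of $\mathcal B$. Indeed, marks below $q$ have the same effect as overriding. Since $(N^2/q)^\ell N^4e^{-p}$ is negligible, w.o.p.\ no choice of at most $\ell$ overrides makes $\mathcal B$ occur.

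\medskip\noindent\textbf{Step 2: Interpolation.}
We maintain an increasing sequence of configurations from $Y_\tau$ to $X_\tau^+$, where $X_\tau^+$ means all plus for $\tau\le0$. Consecutive terms form \emph{links} $(z,z^j)$ with $z_j=-1$. Each link carries a thread with two properties:
\begin{itemize}
\item The thread starts before time $0$, and ends within distance $1$ of $j$.
\item The configuration $z$ is obtained by starting from all plus just before the first update of the thread, and overriding some updates of the thread.
\end{itemize}
Initially there are no links. At an update at $k$, apply it to every term. A link with $j=k$ collapses. Any other link remains a link, unless $k\sim j$ and its two ends receive different spins. In that case, insert the configuration obtained from the lower end by overriding this update. Both resulting links get the old thread, extended by this update. Finally, if the update occurs before time $0$ and turns a spin of the top term to minus, add a link back to all plus, whose thread is this single update. Both properties are preserved.

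By \eqref{e:speed}, w.o.p.\ all threads have length at most $\ell$. So Step 1 shows that, w.o.p., the lower ends of all links at time $\tau$ are good. There is exactly one link for each $j\in D'_\tau$. For weights $a\in[0,1]^V$, write $a(D)=\sum_{i\in D}a_i$. Summing over the links, we get, w.o.p.,
\begin{equation}\label{e:drift}
\E\big[a(D'_{\tau+T})\mid\text{updates up to }\tau\big]=\frac12\sum_ia_i\big(P_Tx_i(X_\tau^+)-P_Tx_i(Y_\tau)\big)\le(\mathsf Ka)(D'_\tau).
\end{equation}

\medskip\noindent\textbf{Step 3: Concentration.}
Condition on the updates up to time $\tau$. W.o.p., the indicator of $i\in D'_{\tau+T}$ is unchanged if we ignore the later updates outside $B(i,R)$. The indicators modified in this way split into $N^{o(1)}$ classes of independent variables. By Chernoff's bound, w.o.p.\ the weighted sum in each class is at most twice its mean plus $\log^2N$. Hence \eqref{e:drift} gives, w.o.p.,
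\[
a(D'_{\tau+T})\le(2\mathsf Ka)(D'_\tau)+N^{o(1)}.
\]
Iterate this backward from time $s$, with the deterministic weights $(2\mathsf K)^j\mathbf 1_\Lambda$, until reaching a time in $[s_0,s_0+T)$. We obtain $|D'_s\cap\Lambda|\le e^{-c(s-s_0-T)}|\Lambda|+N^{o(1)}$, a bound that is trivial for $s<s_0$. Since $s_0+T=o(\log N)$, this proves the proposition.
\end{proof}

\subsection{Subcriticality}

We first record that a first-moment bound on supports improves to all moments. For a fixed $T$ and $W\subseteq V$, put
\[
S(W)=\bigcup_{i\in W}S_{0,T}(i),\qquad S^*(W)=\{i:S_{0,T}(i)\cap W\ne\emptyset\}.
\]
For a random set $W$, we write $\lVert W\rVert_p$ for the $L^p$ norm of its size.

\begin{lem}\label{l:moments}
Suppose that the row sums of $\mathsf S_T$ are at most $1/4$. Then for every $p\ge2$ there is $\kappa_p\ge1$, depending also on $T$, such that $\lVert S(W)\rVert_p\le\frac12\max(|W|,\kappa_p)$ for all $W$. If the column sums are at most $1/4$, the same holds for $S^*$.
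\end{lem}

\begin{proof}
We bound the size by the number of pairs $(i,j)$ with $j\in S_{0,T}(i)$ and with $i\in W$, respectively $j\in W$. By \eqref{e:speed}, there is a constant $r$ such that the pairs in which the cone of $i$ leaves $B(i,r)$ contribute at most $|W|/8$ in $L^p$. The number of remaining pairs has mean at most $|W|/4$. It is a sum over $W$ of bounded variables with a bounded range of dependence, so it deviates from its mean by at most $C_{p,T}\sqrt{|W|}$ in $L^p$.
\end{proof}

Suppose that each set $W_{a+1}$ is contained in the image of $W_a$ under a fresh independent copy of a map to which the lemma applies. By induction,
\begin{equation}\label{e:return}
\PR\big(|W_a|>\kappa_p\text{ for all }0\le a\le\ell\big)\le2^{-p\ell}\,\E|W_0|^p.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:support}]
\textbf{Row sums:} Fix $\epsilon>0$ and a large $A$, and let $t\to\infty$. Except with probability $e^{-At}$, the cone of $i$ over $(0,t]$ stays in the interior of $B(i,C_At)$. To bound the size of the support we may thus replace $G$ by this ball, and take $N=\Delta^{C_At+1}$.

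By \eqref{e:speed} we can choose $\delta>0$ so small that, except with probability $e^{-At}$, all cones over $(0,\delta t]$ have radius at most $\epsilon t$. Choose $\eta>0$ with $\Delta^\eta\le e^{c\delta}$, where $c$ is as in Proposition \ref{p:sparse}. Then split $[\delta t,t]$ into a large fixed number of equal intervals $(s,s']$, so that except with probability $e^{-At}$ all cones over these intervals have radius at most $\eta t$. On these events,
\[
S_{0,s'}(v)\subseteq\bigcup_{l\in D_s\cap B(v,\eta t)}S_{0,s}(l)\qquad\text{for every }v.
\]
By Proposition \ref{p:sparse}, w.o.p.\ each of these unions has at most $e^{o(t)}$ terms. The number of intervals is fixed, so $|S_{0,t}(i)|\le e^{o(t)}\Delta^{\epsilon t}$ except with probability $Ce^{-At}$. In the original graph, \eqref{e:speed} gives $\E|S_{0,t}(i)|^2\le e^{Ct}$. Therefore
\[
m_t(i)\le\E|S_{0,t}(i)|\le e^{o(t)}\Delta^{\epsilon t}m_t(i)+Ce^{(C-A)t/2}.
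\]
Since $m_t(i)\ge e^{-t}$, we conclude that $\E|S_{0,t}(i)|=e^{o(t)}m_t(i)$. In particular, the row sums of $\mathsf S_t$ decay exponentially.

\medskip\noindent\textbf{Column sums:} Fix $T$ for which the row sums of $\mathsf S_T$ are at most $1/4$. Fix $A\ge2$ and $\delta\in(0,1/2)$. Let $W_s=S_{s,t}(i)$ for $s\in t-T\N$. Lemma \ref{l:moments} gives $\lVert W_s\rVert_p\le\kappa_p$. By \eqref{e:return} with $p=p(A,\delta)$ large, except with probability $e^{-At}$ there is such an $s\in[0,\delta t]$ with $|W_s|\le\kappa_p$.

If a function of at most $\kappa_p$ spins depends on the spin at $l$, then $l$ is pivotal for it with $\pi$-probability at least $q^{\kappa_p}$. So for $s\le\delta t$, Lemma \ref{l:basic} gives
\begin{equation}\label{e:pivotal}
\PR\big(l\in W_s,\ |W_s|\le\kappa_p\big)\le q^{-\kappa_p}\pi(\partial_lP_{t-s}x_i)\le C_pe^{\delta t}\mathsf G_t(i,l).
\end{equation}
If $j\in S_{0,t}(i)$, then $j\in S_{0,s}(l)$ for some $l\in W_s$. Given $\epsilon>0$, choose $\delta\le\epsilon$ so small that this forces $l\in B(j,\epsilon t)$, except with probability $e^{-At}$. Then
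\[
\mathsf S_t(i,j)\le2e^{-At}+C_pte^{\epsilon t}\sum_{l\in B(j,\epsilon t)}\mathsf G_t(i,l).
\]
Sum this over $i\in B(j,Ct)$. By \eqref{e:speed}, the other $i$ contribute at most $e^{-t}$. With $A$ large and $\epsilon$ small, the bound on $\mn{\mathsf G_t}$ shows that the column sums decay exponentially. For bounded $t$, the bound on $\mn{\mathsf S_t}$ follows from \eqref{e:speed}.

\medskip\noindent\textbf{Comparison with $\mathsf G_t$:} Summing \eqref{e:pivotal} over $l$ and $s$ gives
\[
m_t(i)\le e^{-At}+C_pte^{\delta t}\sum_l\mathsf G_t(i,l).
\]
Here $m_t(i)\ge e^{-t}$ and $\delta$ is arbitrary, so $m_t(i)\le e^{o(t)}\sum_l\mathsf G_t(i,l)$. Conversely, $\sum_l\mathsf S_t(i,l)x_l-P_tx_i$ is increasing by \eqref{e:lip}. By FKG its covariance with $\sum_jx_j$ is nonnegative, whence $\sum_j\mathsf G_t(i,j)\le\chi\,\E|S_{0,t}(i)|$.
\end{proof}

\section{Local approximation of the density}\label{s:local}

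From now on $N=n=|V|$. Since $H(0)\le Cn$ and entropy decays exponentially, there is $C_0\ge1$ with $H(C_0\log n)\le1/n$. In this section the initial state $x$ and the time
\[
t\in J:=\big[\tfrac14\log n,\ 2C_0\log n\big]
\]
may depend on $n$ arbitrarily. Estimates proved for all such sequences hold uniformly. The letter $M$ denotes a sequence with $1\le M\le n^{o(1)}$. A sequence that is $O(1/M)$ for every such $M$ is $n^{-\Omega(1)}$.

\subsection{Domination}

For a path $\gamma$, let $Z^\gamma$ be the dynamics from $x$ with a forced flip of $j_{a-1}$ at each jump time $s_a$. Set
\[
W_\gamma=\prod_a\partial_{j_{a-1}}b_{j_a}(Z^\gamma_{s_a})\in(0,1],\qquad\nu_\gamma(g)=\E\big[W_\gamma\,g(Z_t^\gamma)\big].
\]
The integrand of \eqref{e:paths}, evaluated at $x$, is $\nu_\gamma(\partial_kf)$. Since $\mu_t(\cL f)=\cL P_tf(x)$, we get
\begin{equation}\label{e:flow}
\mu_t(\cL f)=\sum_k(\nu_k^+-\nu_k^-)(\partial_kf),\qquad\nu_k^\pm:=\sum_j(b_j(x)-x_j)_\pm\int_{\gamma:j\to k}\nu_\gamma\,\dd\gamma.
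\end{equation}
Taking $f=x_k$ in \eqref{e:paths}, and using \eqref{e:lip} and Theorem \ref{t:support}, we see that
\begin{equation}\label{e:mass}
\nu_k^\pm(1)\le2\,\E|S_{0,t}(k)|\le n^{o(1)}m_t(k).
\end{equation}
The paths ending at $k$ have total measure at most $e^{\Delta t}\le n^C$, so negligible errors stay negligible after integration over $\gamma$. Those with at least $R$ jumps in the last $r$ units of time have measure at most $e^{\Delta t}(Cr/R)^R$. We may therefore assume that $\gamma$ has at most $\log^2n$ jumps. For any given $r=o(\log n)$, we may also assume that it has $o(\log n)$ jumps after time $t-r$.

Fix $T\ge1$ with $\mn{\mathsf S_T}\le1/4$, and put $\tau_a=(t-aT)_+$. \emph{Slab} $a$ is the interval $(\tau_a,\tau_{a-1}]$, and $S_a,S_a^*$ are its support maps. The slab that starts at time $0$ may be shorter, which costs only a constant factor below. A \emph{cell} is a pair formed by a vertex and a slab. The updates $\omega$ in different cells are independent.

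\begin{lem}\label{l:explore}
Fix $\gamma$ and $a_0\ge0$. There is a procedure that reveals cells one at a time, all in slabs $a>a_0$, such that the set $Q$ of revealed cells has the following properties.
\begin{enumerate}
\item It contains the cells of all forced flips before time $\tau_{a_0}$, and its content determines the factors of $W_\gamma$ before that time.
\item For every $p\ge2$, $\lVert Q\rVert_p\le C_p\log^3n$.
\item For $r\in T\N$, its cells after time $t-r$ lie in the cones over $(t-r,t]$ of the vertices within distance $1$ of those that $\gamma$ visits after time $t-r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V_a$ be the set of vertices within distance $1$ of those visited by $\gamma$ in slab $a$. Start with $U_{a_0}=\emptyset$. In slab $a$, reveal the cells in the cones of the vertices of $U_{a-1}\cup V_a$. Let $U_a$ be the union of $S_a(U_{a-1})$ and of the revealed cones that meet $V_a$.

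A cone that avoids $V_a$ contains no forced flip. So the revealed cells and the spins of $Z^\gamma_{\tau_a}$ on $U_a$ determine both the spins of $Z^\gamma_{\tau_{a-1}}$ on $U_{a-1}$ and the factors of $W_\gamma$ in slab $a$. Since $Z_0^\gamma=x$, the first property follows. The third holds by construction. Finally, Lemma \ref{l:moments} gives $\lVert U_a\rVert_p\le\frac12\lVert U_{a-1}\rVert_p+C_p\log^2n$, and there are $O(\log n)$ slabs.
\end{proof}

Run this procedure on updates $\omega'$ that are independent of $\omega$. Let $\hat\omega$ agree with $\omega'$ on $Q$ and with $\omega$ elsewhere. Then $\hat\omega$ has the law of $\omega$, and the procedure makes the same observations on $\hat\omega$ as on $\omega'$. We drive $Z=Z^\gamma$ by $\hat\omega$, and an ordinary chain $X$ from $x$ by $\omega$. Thus $X$ is independent of $\omega'$. The sets $E_a$ where $X_{\tau_a}$ and $Z_{\tau_a}$ differ satisfy
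\begin{equation}\label{e:disagree}
E_{a-1}\subseteq S_a^*(E_a)\cup\{i:\text{the cone of $i$ in slab $a$ meets }Q\}\qquad(a>a_0),
\end{equation}
where supports and cones are those of $\omega$.

\begin{prop}\label{p:domination}
There is $L=n^{o(1)}$, independent of $x$, $t\in J$ and $k$, such that $\nu_k^\pm(1)\le Lm_t(k)$ and the positive part of $\nu_k^\pm-Lm_t(k)\mu_t$ has negligible mass. Consequently,
\begin{equation}\label{e:apriori}
I_x(t)\le CL^2\lVert m_t\rVert_2^2.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{e:disagree} and Lemma \ref{l:moments}, applied conditionally on $\omega'$, we have $\lVert E_{a_0}\rVert_p\le C_p\log^3n$. Let $p\to\infty$ so slowly that $p\le\log\log n$ and $C_p,\kappa_p\le\sqrt{\log n}$. Take $a_0=\lceil p^{-1/2}\log n\rceil$. We may assume that $\gamma$ has at most $R=o(\log n)$ jumps after $\tau_{a_0}$. Let $W'$ be the product of the earlier factors of $W_\gamma$. It is a function of $\omega'$, and $c^RW'\le W_\gamma\le W'$.

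Let $0\le g\le1$. Lemma \ref{l:flips} removes the late flips:
\[
\nu_\gamma(g)\le C^R\,\E\big[W'\,P_{a_0T}g(Z_{\tau_{a_0}})\big].
\]
Continue both chains from time $\tau_{a_0}$ with the updates $\omega$ and with no forced flips. By \eqref{e:return}, they differ in at most $\kappa_p$ spins at one of the times $\tau_{a_0},\dots,\tau_1$, except with probability $(2^{1-a_0}C_p\log^3n)^p$. This is negligible. At the first such time, at least one unit of time remains. So Lemma \ref{l:flips} lets us replace the state of $Z$ by that of $X$, at the cost of a factor $C^{\kappa_p}$. As $X$ is independent of $W'$, up to a negligible error we have
\[
\nu_\gamma(g)\le C^{R+\kappa_p}\,\E[W']\,\mu_t(g)\le n^{o(1)}\nu_\gamma(1)\mu_t(g).
\]
Integrating over $\gamma$ and using \eqref{e:mass} proves the first assertion.

Now take $f=u_t$ in \eqref{e:flow}. By Cauchy-Schwarz, $I_x(t)\le CL\lVert m_t\rVert_2\sqrt{I_x(t)}$ up to a negligible error. Since $\lVert m_t\rVert_2\ge e^{-t}\ge n^{-C}$, this gives \eqref{e:apriori}.
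\end{proof}

\subsection{Locality}

We next show that the densities of $\nu_k^\pm$ with respect to $\mu_t$ depend essentially only on the spins near $k$. For a signed measure, $\lVert\cdot\rVert$ is the total mass of its absolute value.

\begin{lem}\label{l:kernel}
For every $M$ there are $r,R=o(\log n)$ with the following property. For each $k$ and each sign there is a Markov kernel $\mathcal K$, which reads and changes only the spins in $B(k,R)$, such that up to a negligible error
\[
\big\lVert\nu_k^\pm-\nu_k^\pm(1)\,\mu_t\mathcal K\big\rVert\le C\nu_k^\pm(1)\bigg(\frac1M+\sum_{l\in B(k,R)}\int_{t-r}^t\mu_s|\partial_lu_s|\,\dd s\bigg).
\]
\end{lem}

\begin{proof}
Use Lemma \ref{l:explore} with $a_0=0$, so that $W_\gamma$ is a function of $\omega'$. Then $\nu_k^\pm$ is a mixture of the conditional laws of $Z_t$ given $(\gamma,\omega')$. It suffices to approximate each of these laws, and we may discard a negligible set of pairs $(\gamma,\omega')$.

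We may thus assume that $|Q|\le L_0$, for a fixed $L_0=n^{o(1)}$. Choose $r_1=o(\log n)$ in $T\N$ with $L_04^{-r_1/T}\le1/M$. We may also assume that the cells of $Q$ after time $t-r_1$ are within distance $o(\log n)$ of $k$, and that the finite speed bounds used below for $\hat\omega$ hold w.o.p.\ conditionally on $\omega'$. Fix such a pair $(\gamma,\omega')$. The set $Q$ and its content are now deterministic. The radii and times chosen below do not depend on the pair.

\medskip\noindent\textbf{Step 1: The chains agree far from $k$.}
By \eqref{e:disagree}, every disagreement at time $t$ is reached, through successive supports, from a cone that meets $Q$. The column sums of $\mathsf S_T$ are at most $1/4$. So the expected number of vertices reached from cells before time $t-r_1$ is at most $CL_04^{-r_1/T}$. The later cells are near $k$, and finite speed applies to them. Hence there is a ball $B=B(k,o(\log n))$ such that $Z_t=X_t$ outside $B$, except with probability $C/M$.

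\medskip\noindent\textbf{Step 2: The spins of $Z_t$ in $B$ use few cells.}
W.o.p.\ all cones over single slabs, for both $\omega$ and $\hat\omega$, have radius at most some $R_0=o(\log n)$. Let $\Lambda_0$ consist of $B$ and of all vertices within distance $2R_0$ of a cell of $Q$. Then $|\Lambda_0|\le n^{o(1)}$. Define $\Lambda_a=\Lambda_0\cup S_a(\Lambda_{a-1})$, with the supports of $\omega$.

For each $i\in\Lambda_{a-1}$, either its cone in slab $a$ avoids $Q$, or its $\hat\omega$-cone lies in $\Lambda_0$. In both cases, $Z_{\tau_{a-1}}(i)$ is determined by the updates in its cone and by the spins of $Z_{\tau_a}$ on $\Lambda_a$.

The row sums of $\mathsf S_T$ are at most $1/4$. So, except with probability $1/M$, every sequence of successive supports that starts in $\Lambda_0$, in any slab, ends within $C\log(M|\Lambda_0|t)=o(\log n)$ slabs. By finite speed, all the sets $\Lambda_a$ and their cones then lie in a deterministic set $\Lambda=B(\Lambda_0,o(\log n))$, of size $n^{o(1)}$. Thus, except with probability $C/M$, ignoring the updates outside $\Lambda$ does not change $Z_t$ on $B$.

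\medskip\noindent\textbf{Step 3: Decoupling the early cells.}
Choose $r=o(\log n)$ in $T\N$ with $|\Lambda|4^{-r/T}\le1/M$. By finite speed, there is a ball $B'=B(k,o(\log n))$ that w.o.p.\ contains the cones of $B$ over $(t-r,t]$. Let $\omega_{\rm early}$ be the restriction of $\omega$ to $\Lambda\times(0,t-r]$, and $\omega_{\rm late}$ its restriction to $B'\times(t-r,t]$. By Step 2 there is a deterministic function $\Xi$ such that $Z_t|_B=\Xi(\omega_{\rm early},\omega_{\rm late})$, except with probability $C/M$.

Let $\tilde X$ be the chain obtained from $X$ by replacing $\omega_{\rm early}$ with an independent copy. The count of Step 1 gives $\PR(\tilde X_t\ne X_t)\le C/M$. Moreover, $(\tilde X,\omega_{\rm late})$ has the law of $(X,\omega_{\rm late})$ and is independent of $\omega_{\rm early}$. Up to an error $C/M$, we can therefore sample $Z_t$ as follows: take $X_t$ and overwrite it on $B$ by $\Xi(\omega'',\omega_{\rm late})$, where $\omega''$ is an independent copy of $\omega_{\rm early}$.

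\medskip\noindent\textbf{Step 4: Sampling the late cells from $X_t$.}
Given the trajectory of $X$ during $[t-r,t]$, the law of $\omega_{\rm late}$ depends only on the restriction of that trajectory to $B(B',1)$. Indeed, the marks of the flips are uniform on the ranges that cause those flips, and the other updates form a Poisson process on the complementary ranges.

Given $X_t$, the time-reversed trajectory is Markov, with flip rates $c_l(y)h_s(y^l)/h_s(y)$ at time $s$. These rates are bounded, and differ from $c_l(y)$ by at most $C|\partial_lu_s(y)|$. Using common clocks of bounded rate, couple the reversed trajectory with an ordinary dynamics started from $X_t$, in which only the vertices of $B(k,R-1)$ move. By finite speed there is $R=o(\log n)$ such that the two agree on $B(B',1)$ for time $r$, unless the difference in rates changes the outcome of a ring in $B(k,R)$ or a negligible event occurs. The former has probability at most $C\sum_{l\in B(k,R)}\int_{t-r}^t\mu_s|\partial_lu_s|\,\dd s$.

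The required kernel runs this restricted dynamics from its input, reverses it, samples $\omega_{\rm late}$ from the result, and overwrites the input on $B$ as in Step 3.
\end{proof}

For the rest of this section we assume in addition that
\begin{equation}\label{e:near}
\lVert m_t\rVert_2\le n^{o(1)}.
\end{equation}
Since $\lVert m_t\rVert_2\ge\sqrt ne^{-t}$, this forces $t\ge(\frac12-o(1))\log n$. By Lemma \ref{l:basic} and \eqref{e:apriori}, both $I_x$ and $H_x$ are at most $n^{o(1)}$ on $[t-r,t]$, for any $r=o(\log n)$.

\begin{defn}
A family $v=(v_k)_{k\in V}$ of functions, depending on $n$, is \emph{local} if each $v_k$ depends only on the spins within distance $o(\log n)$ of $k$. It is \emph{tame} if $\lVert v\rVert_{[2]}\le n^{o(1)}$, $\lVert v\rVert_{[\infty]}\le n^{-\Omega(1)}$, and for every $M$ it is within $1/M$ of a local family in the norm $\lVert\cdot\rVert_{[2]}$.
\end{defn}

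\begin{prop}\label{p:flow}
For every $M$ there is a tame local family $w$ such that, whenever $\lVert\nabla f\rVert_{[\infty]}=O(1)$,
\[
\big|\mu_t(\cL f)-\mu_t(w\cdot\nabla f)\big|\le M^{-1}\mu_t\big(|\nabla f|^2\big)^{1/2}+n^{-\omega(1)}.
\]
\end{prop}

\begin{proof}
Apply Lemma \ref{l:kernel} with a sequence $M'$ in place of $M$. Let $\bar\mu_k$ be obtained from $\mu_t$ by resampling the spins in $B(k,R)$ from their conditional law under $\pi$. By Pinsker's inequality and \eqref{e:lsi},
\[
\lVert\mu_t-\bar\mu_k\rVert^2\le C\sum_{l\in B(k,R)}\mu_t\big((\partial_lu_t)^2\big).
\]
Let $\epsilon_k$ be $\lVert\mu_t-\bar\mu_k\rVert$ plus the sum over $l$ in Lemma \ref{l:kernel}. The bound on $I_x$ gives $\sum_k\epsilon_k^2\le n^{o(1)}$.

Under $\bar\mu_k$, the conditional law of the ball given its complement depends only on the adjacent spins. So the density of $\nu_k^\pm(1)\bar\mu_k\mathcal K$ with respect to $\bar\mu_k$ depends only on $B(k,R+1)$. Let $w_k^\pm$ be this density, truncated at $Lm_t(k)$. Let $g_k^\pm$ be the density of $\nu_k^\pm$ with respect to $\mu_t$, truncated at the same level. The minimum of two measures is Lipschitz in each of them. Hence, up to a negligible error,
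\[
\mu_t|g_k^\pm-w_k^\pm|\le CLm_t(k)\,(1/M'+\epsilon_k).
\]
Put $w=w^+-w^-$ and $g=g^+-g^-$. Since $\lVert m_t\rVert_\infty\le n^{-c}$, the local family $w$ is tame, and
\[
\mu_t\big(|g-w|^2\big)\le CL^2\sum_km_t(k)^2\Big(\frac1{M'}+\epsilon_k\Big)+n^{-\omega(1)}\le\frac{CL^2\lVert m_t\rVert_2^2}{M'}+n^{-\Omega(1)}.
\]
The numerator is at most $n^{o(1)}$ and does not depend on $M'$, so we can make the right side at most $M^{-2}$. By \eqref{e:flow} and Proposition \ref{p:domination}, $\mu_t(\cL f)=\mu_t(g\cdot\nabla f)$ up to a negligible error. The claim follows by Cauchy-Schwarz.
\end{proof}

\subsection{The Poisson equation}

Let $\cF$ be the class of functions $F$, depending on $n$, such that $\cL F=\sum_kg_k$ for a tame local family $g$, up to a uniformly negligible error. This is a linear space. By finite speed it is preserved by $P_r$ for $r=o(\log n)$.

\begin{lem}\label{l:tame}
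If $F\in\cF$, then $\nabla F$ is tame. If $v$ and $v'$ are tame, then
\begin{equation}\label{e:conc}
\mu_t\big|v\cdot v'-\pi(v\cdot v')\big|\le n^{-\Omega(1)}.
\end{equation}
\end{lem}

\begin{proof}
We have $\nabla F=-\int_0^\infty\nabla P_s\cL F\,\dd s$. For $p\in\{2,\infty\}$, Theorem \ref{t:support} and \eqref{e:lip} give
\[
\lVert\nabla P_s\cL F\rVert_{[p]}\le Ce^{-cs}\lVert\nabla\cL F\rVert_{[p]}\le e^{-cs}\big(n^{o(1)}\lVert g\rVert_{[p]}+n^{-\omega(1)}\big).
\]
This proves the two norm bounds. It also lets us cut the integral at a time $o(\log n)$, with any prescribed error $1/M$. By finite speed, what remains is local up to a negligible error.

If $v$ and $v'$ are local, then $\lVert\nabla(v\cdot v')\rVert_{[2]}\le n^{o(1)}\lVert v\rVert_{[\infty]}\lVert v'\rVert_{[2]}\le n^{-\Omega(1)}$, and \eqref{e:conc} follows from \eqref{e:herbst}. In general, replace $v$ and $v'$ by local approximations, truncated so that no sup norm increases. This changes $v\cdot v'$ by at most $(\lVert v\rVert_{[2]}+\lVert v'\rVert_{[2]})/M$, and $M$ is arbitrary.
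\end{proof}

\begin{prop}\label{p:approx}
For every $M$ there is $F\in\cF$ such that
\begin{equation}\label{e:gradient}
\mu_t\big(|\nabla u_t-\nabla F|^2\big)\le CM^{-2},
\end{equation}
and such that, for every $f\in\cF$,
\begin{equation}\label{e:dual}
\big|\mu_t(\cL f)+\cE(F,f)\big|\le CM^{-1}\cE(f,f)^{1/2}+n^{-\Omega(1)}.
\end{equation}
\end{prop}

\begin{proof}
Take $w$ from Proposition \ref{p:flow}. Write $y_{-k}$ for the spins other than $y_k$, and put
\[
g_k(y)=\frac{y_k\,\pi(w_k\mid y_{-k})}{2\,\pi(y_k\mid y_{-k})}.
\]
This family is tame and local, and $\pi(g_kf)=\pi(w_k\partial_kf)$ for all $f$. In particular $\pi(g_k)=0$, so we can solve $\cL F=\sum_kg_k$. Then $F\in\cF$, and the tame family $v_k=w_k+\alpha_k\partial_kF$ satisfies
\begin{equation}\label{e:divfree}
\pi(v\cdot\nabla f)=\pi(w\cdot\nabla f)+\cE(F,f)=0\qquad\text{for all }f.
\end{equation}
For $f\in\cF$, use \eqref{e:conc} to replace $\mu_t$ by $\pi$ in the terms $\mu_t(w\cdot\nabla f)$ and $\mu_t(|\nabla f|^2)$ of Proposition \ref{p:flow}. This proves \eqref{e:dual}.

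Now let $f=u_t-F$ and $A=\mu_t(|\nabla f|^2)$. Put $\psi_k(z)=\tanh z/(1+b_k\tanh z)$. On bounded intervals, $\psi_k'\ge c$ and $\psi_k(z)=z+O(z^2)$. Since $\partial_kh_t=\psi_k(\partial_ku_t)\,\pi(h_t\mid y_{-k})$, we have
\[
-\mu_t(\cL f)=\cE(h_t,f)=\sum_k\mu_t\big(\alpha_k\psi_k(\partial_ku_t)\,\partial_kf\big).
\]
Using Proposition \ref{p:flow} and $\sum_k\lVert\partial_kF\rVert_\infty^4\le n^{-\Omega(1)}$, we obtain
\[
cA\le\sum_k\mu_t\Big(\alpha_k\big[\psi_k(\partial_ku_t)-\psi_k(\partial_kF)\big]\partial_kf\Big)\le-\mu_t(v\cdot\nabla f)+\frac{C\sqrt A}M+n^{-\omega(1)}.
\]
It remains to show that $|\mu_t(v\cdot\nabla f)|\le n^{-\Omega(1)}$. We have $\partial_kh_t/h_t=\partial_ku_t+O((\partial_ku_t)^2)$. So \eqref{e:divfree}, applied to $h_t$, gives
\[
|\mu_t(v\cdot\nabla u_t)|\le C\lVert v\rVert_{[\infty]}I_x(t)\le n^{-\Omega(1)}.
\]
Applied to $F$ and combined with \eqref{e:conc}, it gives $|\mu_t(v\cdot\nabla F)|\le n^{-\Omega(1)}$. This proves \eqref{e:gradient}.
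\end{proof}

\begin{cor}\label{c:main}
Suppose that $t\le C_0\log n$ satisfies \eqref{e:near}.
\begin{enumerate}
\item We have $\varepsilon_x(t)\le n^{-\Omega(1)}$.
\item For every $M$ and every $r=o(\log n)$ there is a finite measure $\sigma$ on $[c,\infty)$ such that
\[
\sup_{0\le s\le r}\Big|I_x(t+s)-\int e^{-2zs}\sigma(\dd z)\Big|\le\frac1M.
\]
\end{enumerate}
\end{cor}

\begin{proof}
Let $F$ be as in Proposition \ref{p:approx}. By \eqref{e:gradient} and \eqref{e:conc},
\[
\mu_t\big|\Gamma(u_t)-\cE(F,F)\big|\le C\big(1+\sqrt{I_x(t)}\big)/M.
\]
Since $|\partial_ku_t|^3\le C(\partial_ku_t-\partial_kF)^2+C|\partial_kF|^3$, we also have $\sum_k\mu_t(|\partial_ku_t|^3)\le C/M$. Therefore
\begin{equation}\label{e:energy}
\varepsilon_x(t)+\big|I_x(t)-\cE(F,F)\big|\le C\big(1+L\lVert m_t\rVert_2\big)/M.
\end{equation}
The numerator is $n^{o(1)}$ and does not depend on $M$, so the first claim follows.

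Let $0\le s\le r$ depend on $n$, and let $F'$ be given by Proposition \ref{p:approx} at time $t+s$. Put $f=F'-P_sF\in\cF$. We have $\mu_{t+s}(\cL f)=\mu_t(\cL P_sf)$. Applying \eqref{e:dual} to both sides yields
\[
\cE(f,f)=\cE(F',f)-\cE(F,P_sf)\le CM^{-1}\cE(f,f)^{1/2}+n^{-\Omega(1)},
\]
so $\cE(f,f)\le CM^{-2}$. Together with \eqref{e:energy} at time $t+s$, this gives
\[
\big|I_x(t+s)-\cE(P_sF,P_sF)\big|\le C\big(1+L\lVert m_t\rVert_2\big)/M.
\]
By the spectral theorem and the spectral gap, $\cE(P_sF,P_sF)=\int e^{-2zs}\sigma(\dd z)$ for a measure $\sigma$ on $[c,\infty)$ that does not depend on $s$. Enlarging $M$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{t:general} and \ref{t:profile}}

Apply \eqref{e:herbst} to the chain $X^+$ and the function $\sum_im_t(i)x_i$. This gives
\begin{equation}\label{e:lower}
\lVert m_t\rVert_2\le C\sqrt{1+H(t)}.
\end{equation}
In particular, $\frac12\log n-C\le t_n\le C_0\log n$. Combining \eqref{e:lower} with $H_x\le CI_x$ and \eqref{e:apriori}, we get
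\begin{equation}\label{e:center}
n^{-o(1)}\le\lVert m_{t_n}\rVert_2\le C.
\end{equation}
The next lemma turns rough bounds on the magnetization into exact information inside the window.

\begin{lem}\label{l:rates}
Let $0\le\lambda_-\le\lambda_+\le1$. Suppose that there is $L_1=n^{o(1)}$ such that, for every nonnegative $r=o(\log n)$ and all large $n$,
\[
\lVert m_{t_n-r}\rVert_2\le L_1e^{\lambda_+r}\qquad\text{and}\qquad\lVert m_{t_n+r}\rVert_2\le L_1e^{-\lambda_-r}.
\]
Then, for any initial states $x_n$, every subsequence has a further subsequence along which
\[
2H_{x_n}(t_n+\theta)\longrightarrow\int e^{-2z\theta}\rho(\dd z)\qquad\text{for all }\theta\in\R,
\]
where $\rho$ is a measure of mass at most $1$ on $[c,\infty)\cap[\lambda_-,\lambda_+]$.
\end{lem}

\begin{proof}
Choose $r\to\infty$ with $r=o(\log n)$ and $\log(LL_1)=o(r)$. Apply Corollary \ref{c:main} at time $t_n-r$, over an interval of length $2r$. After reweighting, we obtain measures $\sigma_n$ on $[c,\infty)$ with
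\[
\sup_{|\theta|\le r}\Big|I_{x_n}(t_n+\theta)-\int e^{-2z\theta}\sigma_n(\dd z)\Big|\le e^{-2r}.
\]
Taking $\theta=\mp r$ and using \eqref{e:apriori}, we find
\[
\int e^{2zr}\sigma_n(\dd z)\le e^{2\lambda_+r+o(r)},\qquad\int e^{-2zr}\sigma_n(\dd z)\le e^{-2\lambda_-r+o(r)}.
\]
So for fixed $\theta$ and $\epsilon>0$, the points outside $[\lambda_--\epsilon,\lambda_++\epsilon]$ contribute at most $e^{-2\epsilon r+o(r)}$ to $\int e^{-2z\theta}\sigma_n(\dd z)$.

Next integrate $I_{x_n}$ over $[t_n+\theta,t_n+r]$. Since $H(t_n+r)\le e^{-cr}$ and $\sigma_n$ lives on $[c,\infty)$,
\[
2H_{x_n}(t_n+\theta)=(1+o(1))\int e^{-2z\theta}\,\frac{\sigma_n(\dd z)}z+o(1).
\]
The case $\theta=0$ shows that $\sigma_n(\dd z)/z$ has mass at most $1+o(1)$. Any weak subsequential limit $\rho$ of these measures has the required properties.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t:general}}]
Choose $t_*$ with $\lVert m_{t_*}\rVert_2=\log n$. Every $t\ge t_*$ satisfies \eqref{e:near}. By Corollary \ref{c:main} and the bound $\varepsilon_x\le CI_x$,
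\[
\max_x\int_{t_*}^\infty\varepsilon_x(t)\,\dd t\le n^{-\Omega(1)}\log n+CH(C_0\log n)\longrightarrow0.
\]
Lemma \ref{l:reduction} now gives
\begin{equation}\label{e:allstarts}
\max_x\,\sup_{t\ge t_*}\Big|\dd_x(t)-\Psi\big(\sqrt{2H_x(t)}\big)\Big|\longrightarrow0.
\end{equation}
Since $\Psi$ is increasing, the first claim holds on $[t_*,\infty)$. By \eqref{e:lower} we have $H(t_*)\to\infty$, and hence $\dd(t_*)\to1$. By monotonicity in time, both $\dd(t)$ and $\Psi(\sqrt{2H(t)})$ tend to $1$ uniformly on $[0,t_*]$.

For the second claim, \eqref{e:center} and Lemma \ref{l:basic} give $\lVert m_{t_n-r}\rVert_2\le Ce^r$ and $\lVert m_{t_n+r}\rVert_2\le C$. In particular $t_n-t_*\to\infty$. Apply Lemma \ref{l:rates} with $\lambda_-=0$ and $\lambda_+=1$, and then \eqref{e:allstarts}.
\end{proof}

For Theorem \ref{t:profile}, it remains to find the decay rate of the magnetization.

\begin{lem}\label{l:homog}
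If $G_n\in\cG$ is modeled on $G_\infty$, then $\lambda$ exists and lies in $(0,1]$. Uniformly for $t\in J$,
\[
n^{1/2-o(1)}e^{-\lambda t}\le\lVert m_t\rVert_2\le n^{1/2+o(1)}e^{-\lambda t}+n^{-c}.
\]
\end{lem}

\begin{proof}
Fix a large $s$ and put $\lambda_s=-s^{-1}\log m_s^\infty$. By \eqref{e:speed}, for every $\epsilon>0$, all but $n^{o(1)}$ vertices satisfy $|m_s(i)-m_s^\infty|\le\epsilon$. Lemma \ref{l:basic} then gives $c\le\lambda_s\le1$. Call a vertex \emph{typical} if $m_s(i)$ is within a factor $2$ of $m_s^\infty$. Below, $\epsilon_s$ denotes quantities that do not depend on $n$ and tend to $0$ as $s\to\infty$.

\medskip\noindent\textbf{Proof of the lower bound:} Let $\phi(t)=n^{-1}\sum_{i,j}\mathsf G_t(i,j)$. By the spectral theorem $\phi$ is log-convex, and $1\le\phi(0)\le\chi$. By Theorem \ref{t:support},
\[
\phi(t)=e^{o(t)}\,\frac1n\sum_im_t(i).
\]
So for $n$ large and all $t\ge s$,
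\[
\phi(t)\ge\big(\phi(s)/\chi\big)^{t/s}\ge e^{-(\lambda_s+\epsilon_s)t}.
\]
Letting $n\to\infty$ with $t$ fixed, and then $t\to\infty$, gives $\limsup_t\lambda_t\le\lambda_s+\epsilon_s$. Hence $\lambda=\lim_s\lambda_s$ exists. For $t\in J$, the same two displays and the inequality $\lVert m_t\rVert_2\ge n^{-1/2}\sum_im_t(i)$ give the lower bound, because $s$ is arbitrary.

\medskip\noindent\textbf{Proof of the upper bound:} A disagreement at time $t+s$ has a disagreement at time $t$ in its support. So $m_{t+s}\le\mathsf S_sm_t$, and $m_t\le\mathsf S_s^\ell\mathbf 1$ with $\ell=\lfloor t/s\rfloor$. Write $\mathsf S_s=\mathsf S'+\mathsf S''$, where $\mathsf S'$ keeps the rows of the typical vertices. Then
\[
\mathsf S_s^\ell\mathbf 1=(\mathsf S')^\ell\mathbf 1+\sum_{a<\ell}(\mathsf S')^a\,\mathsf S''\,\mathsf S_s^{\ell-1-a}\mathbf 1.
\]
By Theorem \ref{t:support}, the row sums of $\mathsf S'$ are at most $e^{-(\lambda-\epsilon_s)s}$. The first term thus has $\ell^2$ norm at most $C_s\sqrt n\,e^{-(\lambda-\epsilon_s)t}$. The matrix $\mathsf S''$ has at most $n^{o(1)}$ nonzero rows, so the sum has $\ell^2$ norm at most $\ell n^{o(1)}\mn{\mathsf S_s}^\ell\le n^{-c}$. Here $c$ does not depend on $s$, and the upper bound follows.
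\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t:profile}}]
By \eqref{e:center} and Lemma \ref{l:homog}, we have $\sqrt n\,e^{-\lambda t_n}=n^{o(1)}$. This is the claimed estimate of $t_n$. It also shows that Lemma \ref{l:rates} applies with $\lambda_-=\lambda_+=\lambda$, so every limit $\rho$ is a multiple of the point mass at $\lambda$. For any initial states $x_n$ we therefore have
\[
H_{x_n}(t_n+\theta)-e^{-2\lambda\theta}H_{x_n}(t_n)\longrightarrow0.
\]
Maximizing over the initial state gives $2H(t_n+\theta)\to e^{-2\lambda\theta}$. The first part of Theorem \ref{t:general} yields $\dd(t_n+\theta)\to\Psi(e^{-\lambda\theta})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:examples}]
Fisher's inequality \cite{Fisher} bounds $\pi(x_ix_j)$ by the sum of $(\tanh\beta)^{\text{length}}$ over the self-avoiding walks from $i$ to $j$. So when $(\Delta-1)\tanh\beta<1$, the susceptibility is bounded uniformly over all graphs with degrees at most $\Delta$. In a random regular graph, for fixed $r$, the expected number of vertices whose $r$-ball is not a tree is bounded. Hence there is $r_n\to\infty$ such that, with probability $1-o(1)$, at most $\log n$ vertices have an $r_n$-ball that is not a tree. Theorem \ref{t:profile} applies to every sequence of graphs with this property.

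In the second case, $G_\infty$ is vertex-transitive and $G_n$ is modeled on it. The susceptibility of $G_\infty$ is finite for $\beta<\beta_c$ \cite{ABF,DCT}. By Griffiths' inequality there is an $r$ such that, for the Ising model on an $r$-ball of $G_\infty$, the correlations between the center and the vertices at distance $r$ sum to at most $1/2$. Lieb's refinement \cite{Lieb} allows the first factor in Simon's inequality to be computed in this ball. For large $n$ it follows that $\chi(G_n)\le\Delta^{r+1}+\chi(G_n)/2$, so Theorem \ref{t:profile} applies.
\end{proof}

\end{document}
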